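\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cells}{\mathrm{cells}}
\newcommand{\word}{\mathrm{word}}

\title{\textbf{Efficient codes for one-sided errors\\ with optimal rate at finite block length}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct polynomial-time codes that achieve list-decoding capacity against worst-case \emph{one-sided} errors. These errors turn a $0$ into a $1$ but never the reverse, or, over a larger alphabet, only raise symbols. For every fixed alphabet, every length $N$ and every number of errors, the codes carry only $O(\log N)$ fewer message bits than any code with polynomial list size. In particular they come within $\eps$ of capacity with list size $O(1/\eps)$ at length $O(\eps^{-1}\log \eps^{-1})$. To our knowledge, efficient binary codes achieving list-decoding capacity were previously known only for erasures.

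For random one-sided errors (the Z-channel) and any failure probability $\delta\le 1/2$, the same construction is within $\log(1/\delta)+O(\log N)$ bits of the best code of length $N$. The best published guarantee for polar codes on this channel loses more than $\sqrt N$ bits.

These constructions are randomized. For binary codes and a fixed gap to capacity we also give a deterministic construction with linear-time decoding. The main idea is a tree code in which the message chooses the positions of the ones, one after another. The rate at which wrong branches die then does not depend on where the errors are.
\end{abstract}

\section{Introduction}

Random codes have two virtues that efficient codes have found hard to match. They make the best trade-off among block length, rate and failure probability. They also keep their rate when the errors are chosen by an adversary, provided the decoder may output a short list. Polar codes \cite{Ari09} have recovered much of the first virtue. B\l asiok, Guruswami and Sudan \cite{BGS18} showed that all of them combine a polynomially small gap to capacity with an exponentially small failure probability, and later work made the exponents nearly optimal. The second virtue has been out of reach over the binary alphabet, except for erasures.

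This paper obtains both for one-sided errors. Together with erasures and symmetric bit flips, they form the three basic models of binary noise.

\subsection{Background}

Fix $q\ge 2$ and let $Q=q-1$ and $\Sigma=\{0,1,\dots,Q\}$. For $x\in\Sigma^N$ write $|x|=\sum_i x_i$. Order words coordinatewise. We say that $y$ arises from $x$ by at most $t$ \emph{one-sided errors} if $y\ge x$ and $|y|-|x|\le t$. This is the classical model of asymmetric errors \cite{Var73,Klo81}; some authors reverse the direction. A code is an encoding map into $\Sigma^N$. It is \emph{$(t,L)$-list decodable} if every $y$ arises in this way from the encodings of at most $L$ messages. With logarithms to base $2$ and $h$ the binary entropy function, the list-decoding capacity at $t=\tau N$ is
\[
C_q(\tau)=(1+\tau)\Bigl(\log q-h\Bigl(\frac{\tau}{1+\tau}\Bigr)\Bigr)-\tau\log Q,\qquad 0\le\tau\le Q .
\]
Polyanskii and Zhang \cite{PZ23} determined the binary capacity by random coding; see also \cite{LLP22}, and \cite{ZBJ20} for general adversarial channels. The formula for all $q$ follows from our theorems.

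Random codes come with no efficient decoder. For symmetric errors, capacity is achieved efficiently over large alphabets, by a line of work that runs from \cite{GR08} to \cite{BCPZZ26}. Over the binary alphabet, multilevel concatenation reaches the Blokh--Zyablov bound \cite{GR09}, and reaching capacity is a central open problem. For erasures, random linear codes and Gaussian elimination suffice \cite{Gur03a}. For one-sided errors we know of no earlier efficient code that achieves capacity at any $0<\tau<1$. A code for symmetric errors cannot do so. For instance $C_2(1/4)\approx0.348$ while $1-h(1/4)\approx0.189$, and $C_2(\tau)$ stays positive up to $\tau=1$.

The random counterpart of this model is the \emph{Z-channel}, which turns each $0$ into a $1$ independently with probability $p$. Let $M^*(N,\delta)$ be the largest size of a length-$N$ code with average failure probability at most $\delta$. If $C$ is the Shannon capacity, then $NC-\log M^*$ has order $\sqrt{N\log(1/\delta)}$ for small $\delta\ge 2^{-o(N)}$ \cite{PPV10,PV10,AW14}. Polar codes on symmetric channels were shown to have a polynomial gap to capacity in \cite{GX15,HAU14,BGNRS18}, and a nearly optimal one in \cite{GRY22}. The strongest published result that covers the Z-channel is due to Wang and Duursma \cite{WD21}. For any $\alpha>0$ they reach $\delta=\exp(-N^\beta)$ with $NC-N^{(1+\beta)/2+\alpha}$ message bits, in time $O(N\log N)$.

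\subsection{Our results}

We show the following.
\begin{enumerate}
\item For every fixed $q$, every $t$ and every $L\le N$, there are $(t,L)$-list decodable codes with polynomial-time encoding and decoding that carry
\[
N\,C_q(t/N)-\frac{N\log q}{L+1}-O(\log N)
\]
message bits. The middle term is the usual price of list size $L$ in the random coding argument. For $L=N$ the result is optimal up to $O(\log N)$ bits (Theorems~\ref{thm:main} and~\ref{thm:converse}).
\item On the Z-channel there are polynomial-time codes with failure probability $\delta$ that carry $\log M^*(N,\delta)-\log(1/\delta)-O(\log N)$ bits (Theorem~\ref{thm:z}). So for every $\beta<1$ they reach failure probability $\exp(-N^\beta)$ at the smallest possible gap to capacity, including its leading constant.
\item For $q=2$ and fixed $\tau$ and $\eps$, there are deterministically constructed codes of rate $C_2(\tau)-\eps$ that are list decodable from $\tau N$ one-sided errors in linear time, with constant list size (Theorem~\ref{thm:explicit}).
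\end{enumerate}

In the first two results the code is sampled once, and with high probability it has the stated guarantee. Encoder and decoder are then deterministic, and the adversary may know the code. Their running time is a fixed polynomial for each $q$, but it is well above $N\log N$. We do not resolve the case of symmetric errors. Our decoder relies on the fact that the noise cannot remove a transmitted $1$.

\subsection{Techniques}

Our codes are tree codes, decoded by exploring the tree level by level, as in sequential decoding \cite{Woz57}. Ordinarily each branch carries the next few channel symbols. A burst of noise then keeps many wrong branches alive, and this limits the method to rates below the cutoff rate \cite{JB67}. Attempts to get around that limit, such as Massey's \cite{Mas81}, are what led to polar codes \cite{Ari16}.

We let the branches carry \emph{positions}. View a binary word as a subset of $[N]$. The encoder builds a codeword of weight $w$ by adding one element at a time. Each new element is drawn from the unused positions by hashing the part of the message read so far. The decoder receives a set $y$ of size $s=w+t$ that contains the codeword, and keeps the branches that stay inside $y$. The true branch is never lost. Any branch that has survived $j$ steps survives the next with probability
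\[
\frac{s-j}{N-j},
\]
\emph{whatever $y$ is and whichever positions the branch has used}. If the tree branches at the reciprocal rate, the survivors form a critical branching process. Its tail is light enough for a union bound over all $y$, so the decoder never holds more than $O(N^2)$ branches. The number of leaves is about $\prod_{j<w}\frac{N-j}{s-j}=\binom Nw/\binom sw$, and this is the sphere-packing bound.

For larger alphabets we write symbols in unary, so that one-sided errors again enlarge a set. Uniformly random growth is now suboptimal, and the set has to be steered towards an atypical shape. We steer it with a schedule that is itself drawn at random. A symmetry argument shows that the survival probabilities then still telescope, up to a polynomial factor. For the deterministic construction we add the ones in a constant number of layers. Each layer is a union of short patterns placed in the overlapping neighborhoods of an expander.

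Several supporting ideas are borrowed. Describing a random code by a hash function of limited independence goes back at least to \cite{GI01}. Shortening a list with a hash appears in \cite{Gur03b}, and extending a list of prefixes step by step is used for list recovery in \cite{DW22}. Combining superimposed codes \cite{KS64} with list recovery is due to Indyk, Ngo and Rudra \cite{INR10}. Spreading errors with an expander is due to Alon, Edmonds and Luby \cite{AEL95}.

\section{Main Definitions and Results}

\subsection{Growth processes and tree codes}

In this subsection $\U$ is a set of size $n$. We first describe how a single random codeword is built.

\begin{definition}[Growth process]
A \emph{growth process} of length $w\ge1$ is a random chain $\emptyset=Z_0\subset Z_1\subset\dots\subset Z_w\subseteq\U$ of the following form. For each $j$ there is an integer $d_j\ge1$, and for each possible value $z$ of $Z_{j-1}$ there is a list $D_j(z)$ of $d_j$ distinct elements outside $z$. The set $Z_j$ is $Z_{j-1}$ together with an independently and uniformly chosen entry of $D_j(Z_{j-1})$. The process is \emph{efficient} if the lists can be computed in time $\poly(n)$.
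\end{definition}

The next definition measures how quickly the process leaves any set of size $s$. The bound has to hold from every intermediate state, since the adversary chooses the set after seeing the codeword.

\begin{definition}[Potential]
Let $s\ge w$ and $A\ge1$. Integers $\phi_0=0,\phi_1,\dots,\phi_w$ form an \emph{$(s,A)$-potential} for a growth process if
\[
\Pr[Z_j\subseteq y\mid Z_i=z]\le A\cdot2^{\phi_i-\phi_j}
\]
for all $i<j$, all $y\subseteq\U$ with $|y|\le s$, and all possible values $z$ of $Z_i$.
\end{definition}

A potential is a property of one random chain. It yields a whole code, together with a decoder that works for all $y$ at once.

\begin{theorem}[From potentials to codes]\label{thm:tree}
Given an efficient growth process with an $(s,A)$-potential $\phi$, one can sample a map $E$ from $\{0,1\}^k$ to the possible values of $Z_w$, where $k\ge\phi_w$, such that the following holds with probability at least $1-2^{-n}$. Every $y\subseteq\U$ with $|y|\le s$ contains $E(m)$ for at most $12An^2$ messages $m$. Sampling $E$, evaluating it, and finding these messages from $y$ all take time $\poly(n,A)$.
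\end{theorem}

We prove this in Section~\ref{sec:tree}.

\subsection{Two growth processes}

Over the binary alphabet the simplest process is already optimal.

\begin{lemma}\label{lem:binary}
Let $\U=[N]$ and $1\le w\le s\le N$. The process with $D_j(z)=[N]\setminus z$ has an $(s,2)$-potential with $\phi_w=\lfloor\log(\binom Nw/\binom sw)\rfloor$.
\end{lemma}

For general $q$ let $\U=[N]\times[Q]$. We call its elements \emph{cells} and the sets $\{i\}\times[Q]$ \emph{columns}. For $y\in\Sigma^N$ let $\cells(y)=\{(i,a):1\le a\le y_i\}$, a set of size $|y|$. For $z\subseteq\U$ let $\word(z)\in\Sigma^N$ record the highest cell of $z$ in each column, or $0$ if there is none. Then
\begin{equation}\label{eq:galois}
\word(z)\le y\quad\Longleftrightarrow\quad z\subseteq\cells(y).
\end{equation}
A \emph{type} is an orbit of subsets of $\U$ under permutations of the columns. A \emph{joint type} is an orbit of pairs $z\subseteq z'$. In such a pair each column is in one of $3^Q$ states, so there are at most
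\[
\Lambda=(N+1)^{3^Q}
\]
joint types, and at most that many types. All sets $z$ of a type $T$ have the same size $w(T)$ and the same value $u(T)=|\word(z)|\ge w(T)$. We write $|T|$ for the number of these sets.

\begin{lemma}\label{lem:type}
Fix $q$. Let $T$ be a type with $w=w(T)\ge1$, and let $s\ge w$. In time $\poly(N,s)$ one can sample an efficient growth process whose final set has type $T$, together with integers $\phi_j$ such that $\phi_w=\lfloor\log(|T|/\binom sw)\rfloor$. With probability at least $1-N^{-2}$, these integers form an $(s,2\Lambda N^2)$-potential.
\end{lemma}

To choose the type, define for $0\le t\le QN$
\begin{equation}\label{eq:K}
K(t)=\sup_{0<\theta<1}\theta^t(q-Q\theta)^N=\frac{q^{N+t}N^Nt^t}{Q^t(N+t)^{N+t}}=2^{N C_q(t/N)} .
\end{equation}
The second equality holds because the maximum over $[0,1]$ is at $\theta=qt/(Q(N+t))$. Here $0^0=1$.

\begin{lemma}\label{lem:good-type}
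For every $0\le t\le QN$, some type $T$ satisfies $|T|\big/\binom{u(T)+t}{w(T)}\ge K(t)/\Lambda$.
\end{lemma}

These three lemmas are proved in Section~\ref{sec:growth}.

\subsection{Implications for codes}

We can now state the main theorem. In it and in the converse, the constants in $O(\cdot)$ and $\poly(\cdot)$ depend only on $q$.

\begin{theorem}\label{thm:main}
Fix $q\ge2$. Given $N\ge2$, $0\le t\le QN$ and $1\le L\le N$, a randomized $\poly(N)$-time algorithm outputs a code $\{0,1\}^k\to\Sigma^N$ with
\[
k\ge N\,C_q(t/N)-\frac{N\log q}{L+1}-O(\log N).
\]
With probability $1-O(N^{-2})$ the code is $(t,L)$-list decodable. Encoding and list decoding take deterministic time $\poly(N)$.
\end{theorem}

\begin{proof}
A code with one message meets the bound whenever the bound is not positive, so we ignore such cases. Enumerate the types and take $T$ maximizing the ratio in Lemma~\ref{lem:good-type}. Put $s=u(T)+t$, and apply Lemma~\ref{lem:type} and Theorem~\ref{thm:tree}. This gives a map $E$ on $k'\ge\log K(t)-\log\Lambda-1$ bits, with list bound $B=\poly(N)$.

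Encode $m$ as $\word(E(m))$. All these words have weight $u(T)$. By~\eqref{eq:galois}, $y$ arises from the encoding of $m$ by at most $t$ errors exactly when $|y|\le s$ and $E(m)\subseteq\cells(y)$. So the code is $(t,B)$-list decodable in polynomial time.

To shorten the list, let $c=\lceil\log(BN)+N\log q/(L+1)\rceil$. Draw $g:\{0,1\}^{k'-c}\to\{0,1\}^c$ from an $(L+1)$-wise independent family, and keep only the messages of the form $(m,g(m))$. For a fixed $y$, any $L+1$ entries of its list are all kept with probability at most $2^{-c(L+1)}$. So some $y$ retains more than $L$ entries with probability at most $q^N(B2^{-c})^{L+1}\le N^{-2}$. The new code has $k=k'-c$.
\end{proof}

Taking $L=\lceil2\eps^{-1}\log q\rceil$ gives rate $C_q(\tau)-\eps$ from length $O(\eps^{-1}\log\eps^{-1})$ onward, uniformly in $\tau$. Taking $L=N$ matches the following bound, proved in Section~\ref{sec:converse}.

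\begin{theorem}\label{thm:converse}
A $(t,L)$-list decodable code in $\Sigma^N$ with $M$ messages, where $0\le t\le QN$, satisfies $\log M\le N\,C_q(t/N)+\log L+O(\log N)$.
\end{theorem}

Next we turn to random errors. Here the decoder outputs a single message, and the constants are absolute.

\begin{theorem}\label{thm:z}
Given $N\ge2$ and rationals $0<p<1$ and $0<\delta\le1/2$, a randomized polynomial-time algorithm outputs a binary code of length $N$ with
\[
k\ge\log M^*(N,\delta)-\log(1/\delta)-O(\log N)
\]
message bits. With probability $1-O(N^{-2})$, its average failure probability on the Z-channel with parameter $p$ is at most $\delta$. Encoding and decoding take deterministic time $\poly(N)$.
\end{theorem}

The proof is in Section~\ref{sec:z}. Let $V>0$ be the dispersion of the channel. The moderate deviations theorem \cite{PV10,AW14} states that $NC-\log M^*(N,\delta)=(1+o(1))\sqrt{2NV\ln(1/\delta)}$ whenever $\delta\to0$ and $\ln(1/\delta)=o(N)$. For $\delta=\exp(-N^\beta)$, the loss in Theorem~\ref{thm:z} is of smaller order than this.

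\begin{corollary}
For every Z-channel and every $0<\beta<1$, there are polynomial-time codes with failure probability at most $\exp(-N^\beta)$ and gap to capacity $(1+o(1))\sqrt{2V}\,N^{-(1-\beta)/2}$. No codes with that failure probability have an asymptotically smaller gap.
\end{corollary}

Finally, for a fixed gap no randomness is needed. We prove the following in Section~\ref{sec:explicit}.

\begin{theorem}\label{thm:explicit}
For all $0<\tau<1$ and $\eps>0$ there are a constant $L$ and an infinite family of binary codes of rate at least $C_2(\tau)-\eps$ that are $(\lfloor\tau N\rfloor,L)$-list decodable. They are constructed and encoded in deterministic polynomial time. They are list decoded in deterministic time $O_{\tau,\eps}(N)$ on a word RAM.
\end{theorem}

\section{From potentials to codes}\label{sec:tree}

This section proves Theorem~\ref{thm:tree}. For $i\le j$, let $\sigma(i,j)$ be the maximum of $\Pr[Z_j\subseteq y\mid Z_i=z]$ over all $|y|\le s$ and all possible $z$. By the Markov property, $\sigma(i,j)\le\sigma(l,j)$ for $i\le l\le j$.

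\subsection{The tree}

The potential tells us how many message bits to read before each step. It need not be monotone, so we set
\[
k_j=\min_{l\ge j}\phi_l-\min_{l\ge0}\phi_l,\qquad k=k_w .
\]
Then $0=k_0\le k_1\le\dots\le k_w$, and $k\ge\phi_w$ because $\phi_0=0$.

\begin{lemma}\label{lem:critical}
For all $i\le j$ we have $2^{k_j-k_i}\sigma(i,j)\le A$. Moreover $2^{k_j-k_{j-1}}\le An$ for $j\ge1$.
\end{lemma}

\begin{proof}
Let $l$ minimize $\phi_l$ over $l\ge i$. If $l\ge j$, then $k_j=k_i$ and the first claim is clear. Otherwise $k_j-k_i\le\phi_j-\phi_l$, while $\sigma(i,j)\le\sigma(l,j)\le A2^{\phi_l-\phi_j}$. For the second claim, taking $y$ to be a possible value of $Z_j$ shows that $\sigma(j-1,j)\ge1/d_j\ge1/n$.
\end{proof}

The nodes at depth $j$ are the pairs $(j,v)$ with $v\in\{0,1\}^{k_j}$. The parent of $(j,v)$ is given by the first $k_{j-1}$ bits of $v$. The nodes at depth $w$ are thus the messages, and $k\le w\log(An)$.

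Let $r=3n$. Choose $b=\poly(n,\log A)$ so that $2^b\ge2n^2$ and the nodes can be named by distinct elements of $\F_{2^b}$. Draw a uniformly random polynomial $f$ over this field of degree less than $rw$. The \emph{label} of a node at depth $j\ge1$ is the value of $f$ at its name, read as an integer and reduced modulo $d_j$. Any $rw$ labels are independent, and a label at depth $j$ takes each value with probability at most
\begin{equation}\label{eq:bias}
\frac1{d_j}+2^{-b}\le\Bigl(1+\frac1{2n}\Bigr)\frac1{d_j}.
\end{equation}
Attach the empty set to the root. To a node at depth $j$ whose parent has the set $z$, attach $z$ together with the entry of $D_j(z)$ selected by the node's label. Let $E(m)$ be the set attached to $(w,m)$. It is computed by following one path from the root.

\subsection{Few nodes survive}

Call a node \emph{alive} for $y$ if its set is contained in $y$. Every ancestor of an alive node is alive.

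\begin{lemma}\label{lem:moment}
Fix $y$ with $|y|\le s$, and let $X_j$ be the number of alive nodes at depth $j$. Then $\E[X_j^r]\le(2Arw)^r$.
\end{lemma}

\begin{proof}
Let $S_a=\E[X_j^a]$. This is the sum, over all $a$-tuples of nodes at depth $j$, of the probability that they are all alive. For $a\le r$ each such event involves at most $rw$ labels, so we may treat the labels as independent.

Fix the first $a-1$ nodes of a tuple. Let $\mathcal T$ consist of the root, these nodes and their ancestors, so that $|\mathcal T|\le1+(a-1)w\le rw$. Condition on the labels in $\mathcal T$. Consider a choice for the last node, and let its deepest ancestor in $\mathcal T$ (possibly itself) be at depth $i$. The $j-i$ labels on the path below this ancestor are independent of those in $\mathcal T$. If they were uniform, the last node would be alive with probability at most $\sigma(i,j)$. By~\eqref{eq:bias} the true probability is larger by a factor of at most $(1+\frac1{2n})^w\le2$.

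A node at depth $i$ has $2^{k_j-k_i}$ descendants at depth $j$. By Lemma~\ref{lem:critical}, the choices of the last node that share a given deepest ancestor contribute at most $2A$ in total. Summing over $\mathcal T$ gives $S_a\le2Arw\,S_{a-1}$. Since $S_0=1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
By Lemma~\ref{lem:moment} and Markov's inequality, $\Pr[X_j>4Arw]\le2^{-3n}$. There are at most $2^n$ sets $y$ and $w\le2^n$ depths. So with probability at least $1-2^{-n}$, every $y$ of size at most $s$ has at most $4Arw\le12An^2$ alive nodes at every depth.

The decoder computes the alive nodes one depth at a time, by testing all children of the alive nodes at the previous depth. Each node has at most $An$ children, so this takes time $\poly(n,A)$. The alive nodes at depth $w$ are exactly the messages $m$ with $E(m)\subseteq y$.
\end{proof}

\section{Analysis of the growth processes}\label{sec:growth}

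\subsection{The binary alphabet}

\begin{proof}[Proof of Lemma~\ref{lem:binary}]
Let $P_j=\prod_{l<j}\frac{s-l}{N-l}=\binom sj/\binom Nj$ and $\phi_j=\lfloor\log(1/P_j)\rfloor$. If $|y|\le s$ and $Z_l\subseteq y$, then at most $s-l$ of the $N-l$ candidates for the next step lie in $y$. Hence
\[
\Pr[Z_j\subseteq y\mid Z_i=z]\le P_j/P_i\le2\cdot2^{\phi_i-\phi_j}.\qedhere
\]
\end{proof}

\subsection{Larger alphabets}

\begin{proof}[Proof of Lemma~\ref{lem:type}]
Consider the following experiment. Choose a uniformly random set of type $T$, order its cells uniformly at random, and let $Z_j$ consist of the first $j$ cells. Let $T_j$ be the type of $Z_j$, and call $\mathbf T=(T_0,\dots,T_w)$ the \emph{schedule}. It can be sampled by randomly ordering any one set of type $T$.

All chains that end in a set of type $T$ are equally likely. So, given the schedule, the chain is uniform among the chains with those types. For $z$ of type $T_{j-1}$, let $D_j(z)$ list the cells whose addition gives a set of type $T_j$. By symmetry the length of this list does not depend on $z$. The growth process with these lists is therefore also uniform on the same chains, and so it has the law of the experiment conditioned on $\mathbf T$. It is efficient. We output this process and
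\[
\phi_j=\Bigl\lfloor\log\Bigl(|T_j|\Big/\binom sj\Bigr)\Bigr\rfloor .
\]

Let $J$ be a joint type of pairs of sizes $i<j\le w$, whose larger members have type $T'$. Write $|J|$ for the number of pairs in $J$, and let $p_J=\Pr[(Z_i,Z_j)\in J\mid\mathbf T]$. In the unconditioned experiment, $Z_j$ equals any given set of type $T'$ with probability at most $1/|T'|$, by symmetry. Given $Z_j$, the set $Z_i$ is a uniform $i$-element subset of it. Thus $\E[p_J]\le|J|/(|T'|\binom ji)$. By Markov's inequality and a union bound, with probability at least $1-N^{-2}$ the schedule satisfies
\begin{equation}\label{eq:schedule}
p_J\le\Lambda N^2\,\frac{|J|}{|T'|\binom ji}\qquad\text{for all such }J .
\end{equation}

Fix a schedule satisfying~\eqref{eq:schedule}. The conditioned process is still invariant under permutations of the columns. So $Z_i$ is uniform on $T_i$, and each pair in $J$ has probability $p_J/|J|$. For $z\subseteq z'$ of types $T_i$ and $T_j$, with joint type $J$, this gives
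\[
\Pr[Z_j=z'\mid Z_i=z]=\frac{|T_i|\,p_J}{|J|}\le\Lambda N^2\,\frac{|T_i|}{|T_j|\binom ji}.
\]
If $|y|\le s$, at most $\binom{s-i}{j-i}$ sets $z'$ of size $j$ satisfy $z\subseteq z'\subseteq y$. Using $\binom si\binom{s-i}{j-i}=\binom sj\binom ji$, we conclude that
\[
\Pr[Z_j\subseteq y\mid Z_i=z]\le\Lambda N^2\,\frac{|T_i|/\binom si}{|T_j|/\binom sj}\le2\Lambda N^2\cdot2^{\phi_i-\phi_j}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:good-type}]
Fix $0<\theta<1$ and let $\zeta=1/\theta-1$. Summing in each column over the highest cell $a$ gives
\[
\sum_{z\subseteq\U}\zeta^{|z|}\theta^{|\word(z)|}=\Bigl(1+\sum_{a=1}^Q\zeta(1+\zeta)^{a-1}\theta^a\Bigr)^N=(q-Q\theta)^N .
\]
So some type $T$, with $w=w(T)$ and $u=u(T)$, has $|T|\zeta^w\theta^u\ge(q-Q\theta)^N/\Lambda$. The binomial theorem gives $\binom{u+t}w\zeta^w\le(1+\zeta)^{u+t}=\theta^{-u-t}$. Dividing,
\[
|T|\Big/\binom{u+t}w\ge\theta^t(q-Q\theta)^N/\Lambda .
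\]
There are finitely many types, so the best of them satisfies this for every $\theta$.
\end{proof}

\subsection{A matching upper bound}\label{sec:converse}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Let $n=QN$, and let $\mathcal B(x)$ be the set of words that arise from $x$ by at most $t$ errors. If $n-|x|<t$, then $\mathcal B(x)$ contains $(Q,\dots,Q)$. At most $L$ messages have such an encoding. For the remaining $x$ we find one probability distribution $\nu$ under which every $\mathcal B(x)$ is large.

For $0<\theta<1$, let $\nu_\theta$ be the product distribution on $\Sigma^N$ in which each coordinate equals $Q$ with probability $1/(q-Q\theta)$, and equals each other symbol with probability $(1-\theta)/(q-Q\theta)$. Let $\nu=\int_0^1\nu_\theta\,d\theta$.

Fix $x$ with $n-|x|\ge t$. Give every cell an independent uniform mark in $[0,1]$. Obtain $Y_\theta$ from $x$ by raising each coordinate for as long as the next cell in its column exists and has a mark below $\theta$. For every $y\ge x$,
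\[
\Pr[Y_\theta=y]=\theta^{|y|-|x|}(q-Q\theta)^N\,\nu_\theta(y).
\]
Let $t'=\max(0,t-Q+1)$, and let $\mathcal S$ be the set of $y\ge x$ with $t'\le|y|-|x|\le t$. By~\eqref{eq:K}, $\Pr[Y_\theta\in\mathcal S]\le K(t')\,\nu_\theta(\mathcal B(x))$.

As $\theta$ grows from $0$ to $1$, the difference $|Y_\theta|-|x|$ grows from $0$ to $n-|x|\ge t$. It changes only at the marks, which are almost surely distinct, and by at most $Q$ each time. So $Y_\theta\in\mathcal S$ throughout one of the $n+1$ intervals into which the marks cut $[0,1]$. The shortest of these intervals has expected length $\int_0^{1/(n+1)}(1-(n+1)v)^n\,dv=(n+1)^{-2}$. Integrating over $\theta$ gives $\nu(\mathcal B(x))\ge(n+1)^{-2}/K(t')$.

No word lies in more than $L$ of the sets $\mathcal B(x)$, counted over messages. Hence $M\le L+L(n+1)^2K(t')$. Finally, $a\le a^a/(a-1)^{a-1}\le3a$ for all integers $a\ge1$. By~\eqref{eq:K} this implies $K(a-1)\le3(N+1)K(a)$ for $1\le a\le QN$, so $K(t')\le(3(N+1))^QK(t)$.
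\end{proof}

\section{From worst-case errors to random errors}\label{sec:z}

When a word of weight $w$ is sent over the Z-channel, the number of errors is a binomial variable $S_w$ with parameters $N-w$ and $p$. For $0\le t\le N-w$ put
\[
G(w,t)=\binom Nw\Big/\binom{w+t}w=\binom N{w+t}\Big/\binom{N-w}t .
\]
This is nonincreasing in $t$. It satisfies $G(w,N-w)=1$ and $G(w,t)\ge G(w,t-1)/N$. Let $\eta=1/(20N)$. We first show that an optimal code cannot be much larger than $G(w,t)$ for a suitable pair $(w,t)$.

\begin{lemma}\label{lem:quantile}
For $0<\delta\le1/2$ there are $w$ and $0\le t\le N-w$ with
\[
\Pr[S_w>t]\le(1-\eta)\delta\qquad\text{and}\qquad G(w,t)\ge\frac{\eta^2\,M^*(N,\delta)}{N(N+1)} .
\]
\end{lemma}

\begin{proof}
Take a code of size $M=M^*(N,\delta)$ with average failure probability at most $\delta$. At least $\eta M$ of its messages fail with probability at most $\delta/(1-\eta)$. Among these, $M'\ge\eta M/(N+1)$ have encodings of a common weight $w$. If $\eta M'<1$, then $t=N-w$ proves the lemma. Otherwise let $t$ be the least integer with $G(w,t)\le\eta M'$.

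Given $S_w=a$, the received word is uniform on $\binom{N-w}a$ of the $\binom N{w+a}$ words of weight $w+a$. Decoding regions are disjoint, so the conditional success probabilities of our $M'$ messages sum to at most $G(w,a)$. For $a\ge t$ their average is therefore at most $\eta$. It follows that
\[
\Pr[S_w\ge t]\le\frac{\delta}{(1-\eta)^2}\le\frac23 .
\]
In particular $t\ge1$. By minimality, $G(w,t)\ge G(w,t-1)/N>\eta M'/N$, which is the second claim.

Binomial distributions are log-concave, so $\gamma_a=\Pr[S_w>a]/\Pr[S_w\ge a]$ is nonincreasing in $a$. Hence $\gamma_t^{\,t+1}\le\prod_{a\le t}\gamma_a=\Pr[S_w>t]\le2/3$. This gives
\[
\gamma_t\le(2/3)^{1/(2N)}\le\exp(-1/(5N))\le(1-\eta)^3 ,
\]
and so $\Pr[S_w>t]=\gamma_t\Pr[S_w\ge t]\le(1-\eta)\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:z}]
Find by enumeration the pair $(w,t)$ that maximizes $G(w,t)$ subject to $\Pr[S_w>t]\le(1-\eta)\delta$. Let $B=24N^2$ and $c=\lceil\log(BN^2/(\eta\delta))\rceil$. If $\lfloor\log G(w,t)\rfloor\le c$, then by Lemma~\ref{lem:quantile} a code with one message suffices. Otherwise apply Lemma~\ref{lem:binary} and Theorem~\ref{thm:tree} with $s=w+t$. This gives a map $E$ on $k'\ge\lfloor\log G(w,t)\rfloor$ bits with list bound $B$, except with probability $2^{-N}$. Fix such an $E$.

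Draw $g:\{0,1\}^{k'-c}\to\{0,1\}^c$ from a pairwise independent family, and encode $m$ as $E(m,g(m))$. By Lemma~\ref{lem:quantile}, $k=k'-c$ is as large as claimed. Given $y$ with $|y|\le s$, the decoder computes the list for $E$. It outputs $m'$ if $(m',g(m'))$ is the only entry of that form. It can fail only if $S_w>t$, or if $S_w\le t$ and such an entry has $m'\ne m$.

The first event has probability at most $(1-\eta)\delta$. For the second, condition on $m$, on $g(m)$ and on the noise. This fixes the list, and each $g(m')$ with $m'\ne m$ is still uniform. So the second event has probability at most $B2^{-c}\le\eta\delta/N^2$ on average over $g$. By Markov's inequality it has probability at most $\eta\delta$ for all but an $N^{-2}$ fraction of the choices of $g$.
\end{proof}

\section{A deterministic construction}\label{sec:explicit}

We now prove Theorem~\ref{thm:explicit}, using two published results. A code in $\F^n$ is \emph{$(\gamma',\ell,L_0)$-list recoverable} if the following holds. Whenever all but $\gamma'n$ of the coordinates are each restricted to a set of at most $\ell$ symbols, at most $L_0$ codewords obey the restrictions.

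\begin{theorem}[{Hemenway and Wootters \cite[Section 3.1]{HW18}}]\label{thm:hw}
For every $\gamma>0$ there is $\gamma'>0$ with the following property. For every $\ell$ there are a finite field $\F$, a constant $L_0$, and an explicit infinite family of linear codes over $\F$ of rate at least $1-\gamma$ that are $(\gamma',\ell,L_0)$-list recoverable in deterministic linear time.
\end{theorem}

\begin{theorem}[Alon \cite{Alo21}]\label{thm:alon}
For every $\lambda>0$ there is $d$ such that, for every sufficiently large number of vertices, one can construct in deterministic polynomial time a $d$-regular graph whose nontrivial normalized eigenvalues are at most $\lambda$ in absolute value.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Since $C_2$ is continuous, we may assume that $\tau$ is rational. Let $\omega=(1-\tau)/2$ and $\rho=(1+\tau)/2$. Codewords will have weight $\omega N$, so received words have weight at most $\rho N$.

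\paragraph{Parameters.}
Direct integration gives $\int_0^\omega\log\frac{1-v}{\rho-v}\,dv=C_2(\tau)$. So we can choose an integer $J$ and $0<\gamma<1-\rho$ such that
\begin{equation}\label{eq:riemann}
(1-\gamma)^2\,\frac\omega J\sum_{j=0}^{J-1}\log\frac1{\rho_j+\gamma}\ge C_2(\tau)-\frac\eps2,
\qquad\text{where }\rho_j=\frac{\rho-j\omega/J}{1-j\omega/J}\le\rho .
\end{equation}
Now choose the remaining constants in this order.
\begin{itemize}
\item Take $\gamma'$ from Theorem~\ref{thm:hw}, and $d$ from Theorem~\ref{thm:alon} with $\lambda=\gamma\sqrt{\gamma'}$.
\item Take an integer $\ell$ with $\gamma\ell\log\frac1{\rho+\gamma}\ge dJ/\omega$.
\item Take $\F$, $L_0$ and the family of \emph{outer codes} from Theorem~\ref{thm:hw}.
\item Take an integer $\kappa\ge2\eps^{-1}\log|\F|$ such that $\kappa/\omega$ is an integer.
\end{itemize}
For each large length $n$ of the outer code we build a code of length $N=Jn\kappa/\omega$. A codeword consists of $J$ disjoint \emph{layers}, each of $n\kappa=\omega N/J$ positions. For $0\le j<J$ let
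\[
N_j=N-jn\kappa,\qquad W_j=\frac{dN_j}n\le\frac{dJ\kappa}\omega,\qquad
a_j=\Bigl\lfloor\frac{(1-\gamma)\kappa}{\log|\F|}\log\frac1{\rho_j+\gamma}\Bigr\rfloor .
\]
Note that $N_j/n$ is an integer, and that $W_j$ and $a_j$ do not depend on $n$.

\paragraph{Windows.}
Take the graph of Theorem~\ref{thm:alon} on $[N_j]$, and split its vertices into $n$ groups of equal size. The $v$-th \emph{window} is the list of the $W_j$ neighbors of the vertices in group $v$, with repetitions.

Let $y'\subseteq[N_j]$ have density $\mu\le\rho_j$. Call a window \emph{heavy} if more than a $\rho_j+\gamma$ fraction of its entries lie in $y'$. Let $f(i)$ be the fraction of the neighbors of vertex $i$ that lie in $y'$. The eigenvalue bound gives $\sum_i(f(i)-\mu)^2\le\lambda^2N_j$. By Cauchy--Schwarz, the group of a heavy window contributes at least $\gamma^2N_j/n$ to this sum. So at most $\lambda^2n/\gamma^2=\gamma'n$ windows are heavy.

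\paragraph{Patterns.}
We need a map $\psi_j:\F^{a_j}\to[W_j]^\kappa$ with the following property. For every $S\subseteq[W_j]$ with $|S|\le(\rho_j+\gamma)W_j$, at most $\ell$ symbols are mapped into $S^\kappa$. A random map fails with probability at most
\[
2^{W_j}\bigl(|\F|^{a_j}(\rho_j+\gamma)^\kappa\bigr)^{\ell+1}\le2^{dJ\kappa/\omega}(\rho+\gamma)^{\gamma\kappa(\ell+1)}<1 .
\]
So a suitable map exists. It has constant size, and we find it by exhaustive search.

\paragraph{Encoding.}
Suppose layers $0,\dots,j-1$ have been chosen. Identify the $N_j$ unused positions with $[N_j]$ in increasing order. Encode the next part of the message systematically as $a_j$ outer codewords, and view them as one word $c\in(\F^{a_j})^n$. For each $v\in[n]$, select the entries of window $v$ indexed by $\psi_j(c_v)$. This selects at most $n\kappa$ positions. Add the smallest other unused positions until there are exactly $n\kappa$, and call the result layer $j$. The codeword is the union of the layers. By~\eqref{eq:riemann} and the choice of $\kappa$, the rate is at least
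\[
\frac1N\sum_j(1-\gamma)\,n\,a_j\log|\F|\ \ge\ C_2(\tau)-\frac\eps2-\frac{\log|\F|}\kappa\ \ge\ C_2(\tau)-\eps .
\]

\paragraph{Decoding.}
Let $|y|\le\rho N$. For $j=0,1,\dots,J$ we compute all choices of the first $j$ message parts whose layers lie in $y$. Fix one such choice with $j<J$. Its layers occupy exactly $j\omega N/J$ positions of $y$. So the rest of $y$ has density at most $\rho_j$ among the unused positions, and at most $\gamma'n$ windows are heavy.

If layer $j$ is also to lie in $y$, then each window $v$ that is not heavy allows at most $\ell$ values of $c_v$. List recovery of each of the $a_j$ outer codewords leaves at most $L_0^{a_j}$ candidates for $c$. We compute the layer of each candidate and keep those contained in $y$.

The final list has size at most $L=L_0^{a_0+\dots+a_{J-1}}$. The decoder makes a constant number of passes over the word and a constant number of calls to the outer decoder, so it runs in time $O_{\tau,\eps}(N)$.
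\end{proof}

\end{document}
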